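\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\LL}{\mathbb L}
\newcommand{\MM}{\mathbb M}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fO}{\mathfrak O}
\newcommand{\bU}{\mathbf U}
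\newcommand{\bP}{\mathbf P}
\newcommand{\hh}{\mathsf h}
\newcommand{\nil}{\mathrm{nil}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\pair}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Ell}{Ell}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Exp}{Exp}

\title[Elliptic $R$-matrices and cohomological Hall algebras]
{Elliptic $R$-matrices and cohomological Hall algebras of quivers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For an arbitrary quiver, we prove that the elliptic quantum group generated by the dynamical $R$-matrices of Aganagic--Okounkov is the double of the elliptic cohomological Hall algebra of Yang--Zhao. Its positive half is isomorphic to the algebra of rational sections of the Hall algebra, and its negative half to the opposite of the nilpotent version. This holds on every complex elliptic curve, for non-resonant dynamical parameters, and at every value of the equivariant parameters for which $\hbar$ has infinite order.

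We deduce a PBW theorem with multiplicities given by Kac polynomials, and a sufficient condition for generation by Drinfeld currents. The main tool is a vanishing theorem for factorizable coherent sheaves on the colored Hilbert scheme of the curve.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Elliptic quantum groups were introduced by Felder \cite{F} through elliptic solutions of the dynamical Yang--Baxter equation. For a general quiver there are two geometric candidates for such an algebra, both acting on the equivariant elliptic cohomology of Nakajima quiver varieties. Aganagic--Okounkov \cite{AO} obtain dynamical $R$-matrices from elliptic stable envelopes. Their matrix coefficients generate an algebra, but this definition says little about its size or structure. Yang--Zhao \cite{YZ} start from the elliptic cohomological Hall algebra (CoHA) of the preprojective algebra. It is a sheaf on the colored Hilbert scheme of the curve, and its rational sections include the Drinfeld currents.

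The relation between the two constructions is left open in \cite[\S1.6]{YZ}. It is the elliptic case of the problem of matching the $R$-matrix and Drinfeld realizations of a quantum group. In this paper we determine it for every quiver.

In the first part (\S\S\ref{sec:coha}--\ref{sec:R}), we study modules over the sheaf of Hall algebras, and use them to write every matrix coefficient of the $R$-matrix in terms of Hall operators. In the second part (\S\S\ref{sec:main}--\ref{sec:rep}), we identify the two algebras and derive the consequences.

Let $Q=(I,H)$ be a finite quiver, possibly with loops and multiple arrows, and let $E=\C/\Lambda$. We fix a value $t=((t_h)_{h\in H},\hbar)$ of the equivariant parameters. It is arbitrary, except that $\hbar$ has infinite order in $E$. The dynamical parameter $\lambda\in\C^I$ is always \emph{non-resonant}:
\begin{equation}\label{eq:nonres}
\lambda\cdot d\notin\Lambda+\Z\hbar\qquad\text{for all }0\neq d\in\N^I .
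\end{equation}

\subsection{Local modules}
The elliptic CoHA consists of coherent sheaves $\cP_d$ on the colored symmetric powers $E^{(d)}$. Nilpotent representations give a second algebra $\cP^{\nil}$. We call a right module over either algebra \emph{local} if it factorizes whenever a group of points is in general position with respect to the remaining points and a fixed finite set (Definition~\ref{def:local}). Let $\LL_\lambda$ be the Poincar\'e bundle.

\begin{thm}[Theorem~\ref{thm:local}]\label{A}
For a local module $\cF$, the sheaves $\cF_v\otimes\LL_\lambda$ have no higher cohomology. Their global sections map isomorphically onto the coinvariants $(\cF/\cF\star\cP_{>0})_v\otimes\LL_\lambda$, which have finite support.
\end{thm}

\subsection{The comparison theorem}
Let $\bP$ and $\bP^{\nil}$ be the algebras of rational sections of $\cP\otimes\LL_\lambda$ and $\cP^{\nil}\otimes\LL_\lambda$. They act on the elliptic cohomology of quiver varieties by raising and lowering operators, respectively. Together with a Cartan algebra $\bU^0$ of tautological classes they generate the \emph{Hall double}.

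On the other side, let $\bU$ be generated by the matrix coefficients of the Aganagic--Okounkov $R$-matrices and the inverses of the vacuum coefficients. Let $\bU^{\pm}$ be spanned by the coefficients of the two unipotent Gauss factors. Precise definitions are in \S\ref{subsec:defU}. The following is our main result.

\begin{thm}[Theorems~\ref{thm:main} and \ref{thm:faithful}]\label{B}
The algebra $\bU$ is the Hall double. In each weight we have $\bU=\bU^-\bU^0\bU^+$, and the actions on quiver varieties give algebra isomorphisms
\[
\bP\cong\bU^+,\qquad(\bP^{\nil})^{\mathrm{op}}\cong\bU^-.
\]
\end{thm}

Both inclusions come from Theorem~\ref{A}. Applied to the framed CoHA, it gives a closed formula for the $R$-matrix (Theorem~\ref{thm:gauss}). Applied to framings that form long strings $c,c+\hbar,c+2\hbar,\dots$, it shows that every rational section of the CoHA is a single matrix coefficient of a Gauss factor. We use no generators of the CoHA and no degeneration of the curve. This is why the theorem holds at special values of the $t_h$. We do not treat torsion $\hbar$.

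\subsection{The PBW theorem}
Let $A_d(q)$ be the Kac polynomials of $Q$. The algebras $\bU^\pm$ are filtered by the order of the poles.

\begin{thm}[Theorems~\ref{thm:normal} and \ref{thm:kac}]
\begin{enumerate}
\item Normally ordered expressions of bounded degree and pole order act linearly independently on all sufficiently large quiver varieties.
\item The part of $\bU^{\pm}$ with a given dynamical parameter, and with poles bounded by divisors of degrees $n=(n_i)_{i\in I}$, has Hilbert series
\[
\prod_{0\neq d\in\N^I}(1-y^d)^{-(n\cdot d)\,A_d(1)} .
\]
\end{enumerate}
\end{thm}

Thus $\bU^+$ has the size of the enveloping algebra of elliptic currents in a Lie algebra with root multiplicities $A_d(1)$. This is an elliptic counterpart of Okounkov's conjecture on Kac polynomials.

\subsection{Drinfeld currents and representations}
The quantum group of \cite{YZ} is built from the spherical part of the CoHA. Theorem~\ref{B} shows that the $R$-matrices see the whole CoHA. The two agree in the following cases.

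\begin{thm}[Corollaries~\ref{cor:currents} and \ref{cor:modules}]
Assume that $Q$ has no loops. Assume also that $Q$ is Dynkin, or that no closed path in the double quiver has weight zero in $E$; the latter holds if all $t_h=\hbar/2$. Then $\bU$ is generated by the Drinfeld currents and $\bU^0$. Its irreducible module generated by a vacuum vector is the image of $H^*_c\to H^*$ for the corresponding fixed loci in the quiver varieties.
\end{thm}

\subsection{Related work}
For Yangians, the analogue of Theorem~\ref{B} and Okounkov's conjecture were proved by Botta--Davison \cite{BD} and Schiffmann--Vasserot \cite{SV2}. In $K$-theory there is a conditional result of Negu\c{t} \cite{Ne} and a preprint of Zhu \cite{Z}. The use of the full CoHA for one half and a nilpotent CoHA for the other appears in \cite{SV2,Z}.

In the elliptic case, the two realizations were compared by Enriquez--Felder \cite{EF} for $\mathfrak{sl}_2$ and by Konno \cite{K1} for $\mathfrak{gl}_N$. The link with stable envelopes in type $A$ is made in \cite{FRV,K2}. Konno--Smirnov \cite{KS} construct $L$-operators from stable envelopes for the Jordan and cyclic quivers. Modules over the currents are studied in \cite{GTL}. We know of no earlier comparison for general quivers.

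Several ideas below come from elsewhere. For the framed CoHA, Theorem~\ref{A} recovers the nonabelian stable envelope of Okounkov \cite{O2}. We borrow from him the use of central translations to prove vanishing. The relation of such lifts to vacuum coefficients of $R$-matrices is found in \cite{AO2}. That stable envelopes are Hall products is due to Botta \cite{B1,B2}; see also \cite{BD,BR,COZZ}. We reprove the version we need. Local modules are modeled on the factorizable sheaves of \cite{BFS} and on Mirkovi\'c's locality, as used in \cite[\S5]{YZ}. Long strings are suggested by the limits of Kirillov--Reshetikhin modules in \cite{HJ}.

\section{Reminder on the elliptic cohomological Hall algebra}\label{sec:coha}
In this section we fix notation and collect the geometric input.

\subsection{Theta functions}
Let $\Lambda=\Z+\tau\Z$, and let $\vartheta$ be the odd theta function with simple zeros on $\Lambda$. Put
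\[
\rho(y)=\frac{\vartheta(\hbar-y)}{\vartheta(y)},\qquad\text{so that}\quad\rho(y+1)=\rho(y),\quad\rho(y+\tau)=e^{2\pi i\hbar}\rho(y).
\]
A point of $E^{(v)}=\prod_iE^{v_i}/\mathfrak S_{v_i}$ is a colored multiset $z=(z^i_a)$. The union of multisets is a finite map $\mathbb S:E^{(v)}\times E^{(v')}\to E^{(v+v')}$.

A symmetric function has \emph{multiplier} $\nu\in\C^I$ if it is $1$-periodic in each variable and is multiplied by $e^{2\pi i\nu_j}$ under $z^j_a\mapsto z^j_a+\tau$. Such functions are the sections of a flat line bundle $\LL_\nu$. On $E$, the bundle $\LL_\nu$ has no cohomology unless $\nu\in\Lambda$.

For effective divisors $D=(D_i)_{i\in I}$ on $E$, put $\vartheta_D(z)=\prod_{i,a}\prod_{c\in D_i}\vartheta(z^i_a-c)$. We write $\cF(D)$ for the twist of a sheaf $\cF$ by the divisor of $\vartheta_D$. A single divisor stands for the constant tuple.

\subsection{Quiver varieties}
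Let $\alpha=(v,w)\in\N^I\times\N^I$. We abbreviate $(d,0)$ to $d$. With $C$ the Cartan matrix of $Q$, put
\[
\bar\alpha=w-Cv,\qquad m(\alpha)_i=w_i-v_i+\sum_{h:j\to i}v_j .
\]
Let
\[
\Rep_\alpha=\bigoplus_{h:i\to j}\Hom(V_i,V_j)\oplus\bigoplus_i\Hom(W_i,V_i),\qquad N_\alpha=T^*\Rep_\alpha .
\]
Three groups act on $N_\alpha$: the group $G_v=\prod GL(V_i)$, the diagonal torus $A_w\subset\prod GL(W_i)$, and $T=\Gm^H\times\Gm$. The weights of $\Rep_\alpha$ are $z^j_b-z^i_a+t_h$ and $z^i_a-u^i_k$. The direction dual to a weight $y$ has weight $\hbar-y$.

Let $Z_\alpha$ be the zero set of the moment map $N_\alpha\to\hbar\mathfrak g_v$. Let $Z^{\nil}_\alpha\subset Z_\alpha$ consist of the points whose $G_v$-orbit has $0$ in its closure. A superscript $\flat$ stands for either $\nil$ or nothing.

A point is \emph{stable} if $V$ is generated by the image of $W$. The stable parts of $Z_\alpha$ and $Z_\alpha^{\nil}$ have as quotients the quiver variety $\fM_\alpha$ and its core $\fL_\alpha$. The core is projective and is homotopy equivalent to the smooth variety $\fM_\alpha$, so its homology is pure. It is even by \cite{MN}.

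At a stable nilpotent point the maps $V\to W$ vanish. Hence there is an open embedding
\begin{equation}\label{eq:open}
(Z^{\nil}_{v,w})^{\st}\subset Z_v^{\nil}\times\Hom(W,V),
\end{equation}
whose image contains all points with $W\to V$ surjective. As $w$ grows, $H_*(\fL_{v,w})$ therefore agrees with $H^{\BM}_{G_v}(Z^{\nil}_v)$ in a growing range of degrees. In particular the latter is even. For $Z_d$ we use the following result; see also \cite[Proposition~4.6]{SV1}.

\begin{theorem}[Davison \cite{D}]\label{thm:davison}
Let $Q$ be any quiver, with Euler form $\chi_Q$.
\begin{enumerate}
\item The space $\mathbf H_d=H^{\BM}_{G_d}(Z_d)$ is even. If $\mathbf H_d^k$ is its part of homological degree $-2\chi_Q(d,d)-2k$ on the stack $Z_d/G_d$, then
\[
\mathsf A(q,y):=\sum_{d,k}\dim\mathbf H^k_d\,q^ky^d=\Exp\Big(\sum_{d\neq0}\frac{A_d(q^{-1})}{1-q}\,y^d\Big).
\]
\item Let $T'$ be a torus acting through $T$, whose image contains the scalings of $\Rep_d$ and of its dual. Then the pushforward $H^{\BM}_{T'\times G_d}(Z_d)\to H^{\BM}_{T'\times G_d}(N_d)$ is injective.
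\end{enumerate}
\end{theorem}

\subsection{The sheaves}
Let $B_w=\Lie T\times\C^w$, and let $\pi:B_w\times E^{(v)}\to B_w$ be the projection. We regard $T\times A_w\times G_v$-equivariant elliptic cohomology as a coherent analytic sheaf on $B_w\times E^{(v)}$.

For a point $s$, let $K_s$ be the subgroup of the maximal torus cut out by the characters that vanish at $s$ in $E$. A superscript $s$ denotes $K_s$-fixed points. The stalks are given by ordinary cohomology \cite{Gr,GKV}:
\begin{equation}\label{eq:stalk}
\Ell(Y,Y')_s=H^*_{T\times A_w\times G_v^s}(Y^s,Y'^s)\otimes\cO_s .
\end{equation}
Here the tensor product is over the equivariant cohomology of a point.

For a representation $U$, the product $\vartheta(U)$ of $\vartheta$ over the weights is a section of a line bundle $\Theta(U)$. Define
\[
\cP^\flat_\alpha=\Ell(N_\alpha,N_\alpha\setminus Z_\alpha^\flat)\otimes\Theta(\Rep_\alpha),\qquad
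\cM^\flat_\alpha=\Ell(N^{\st}_\alpha,N^{\st}_\alpha\setminus Z_\alpha^\flat)\otimes\Theta(\Rep_\alpha).
\]
The sheaves $\cP_d$ form the elliptic CoHA of \cite[\S9]{YZ}, twisted by $\Theta(\Rep_d)$. The twist makes the shuffle kernel a section of a flat bundle.

Besides our fixed $t$, we will need $t=0$ once, in \S\ref{subsec:kac}. So until the end of \S\ref{subsec:vanishing} we allow $t=0$ as well. All statements are made near the fiber over $t$.

\begin{prop}\label{prop:flat}
The sheaves $\cP^\flat_\alpha$ and $\cM^\flat_\alpha$ are even and flat over $B_w$. The maps $\cP^{\nil}_\alpha\to\cP_\alpha\to\Theta(\Rep_\alpha)$ are injective, and the first is an isomorphism over a general point of $B_w$. The sheaf $\cP_d^\flat$ is equivariant for the action of $E$ on $E^{(d)}$ by translation.
\end{prop}
\begin{proof}
Put $K=K_s$ and $K'=K\cap\ker\hbar$. By our hypothesis on $t$ the group $\hbar(K)$ is connected, so $K=K'K^0$. The group $K'$ preserves the symplectic form. Hence $N_\alpha^{K'}$ is the doubled representation space of a framed quiver $Q'$, whose vertices are the $K'$-weight spaces of the $V_i$. The moment map, stability and nilpotency restrict to those of $Q'$.

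By the localization theorem, the stalk \eqref{eq:stalk} is the germ, at a general point of $\Lie K^0$, of the corresponding equivariant cohomology group for $Q'$. It therefore suffices to work in ordinary cohomology. There the framing may be replaced by one extra vertex of dimension one. The groups in question are even by Theorem~\ref{thm:davison}(1) and the remarks before it, and hence free over $H^*_{T\times A_w}$. The second map is injective by Theorem~\ref{thm:davison}(2).

Over a very general point of $B_w$, all points of $Z_\alpha^s$ are nilpotent. So the first map is generically an isomorphism, and it is injective by flatness. Finally, translation equivariance holds because the scalars in $G_d$ act trivially on $N_d$.
\end{proof}

\subsection{The Hall product}
Dividing by $\vartheta(\Rep_\alpha)$, we view sections of $\cP^\flat_\alpha$ as meromorphic symmetric functions. The correspondence of extensions with a subrepresentation of dimension $\alpha$ and a quotient of dimension $\beta$ defines an associative product \cite[\S\S9,10]{YZ}; see \cite{B2} for framings. It reads
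\begin{gather*}
f\star g=\sum_{\text{shuffles}}f(z)\,g(z')\,\zeta(z,u\,|\,z',u'),\\
\zeta(z,u\,|\,z',u')=\prod_{h:i\to j}\prod_{a,b}\rho(z^j_a-z'^i_b+t_h)\ \prod_{i,a,k}\rho(z^i_a-u'^i_k)\ \prod_{i,a,b}\rho(z'^i_b-z^i_a).
\end{gather*}
Only the variables $z,z'$ are shuffled. The product is supported on the image of the correspondence. It preserves $\cP^{\nil}$ if one factor is unframed. Let $1_w$ be the unit section of $\cP^\flat_{0,w}$. For unframed $p$ we have
\begin{equation}\label{eq:vac}
1_w\star p=p,\qquad p\star1_w=p\cdot\prod_{i,a,k}\rho(z^i_a-u^i_k).
\end{equation}

For a sheaf $\cF_\alpha$ in degree $\alpha$, put $\cF_\alpha[\lambda]=\cF_\alpha\otimes\LL_{\lambda+\hbar m(\alpha)}$. The multiplier of $\zeta$ is $\hbar m(\beta)$ in $z$ and $\hbar(m(\alpha)-\bar\alpha)$ in $z'$. Therefore
\begin{equation}\label{eq:dyn}
\cP_\alpha[\lambda]\star\cP_\beta[\lambda+\hbar\bar\alpha]\subset\cP_{\alpha+\beta}[\lambda].
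\end{equation}

Two points of $E$ are \emph{linked} if their difference is one of $0,\pm\hbar,\pm t_h,\pm(\hbar-t_h)$. Two finite sets are \emph{unlinked} if no point of one is linked to a point of the other.

\begin{lemma}\label{lem:locality}
Near a point where $(z,u)$ and $(z',u')$ are unlinked, the map $f\boxtimes g\mapsto fg\zeta$ gives isomorphisms $\cP^\flat_\alpha\boxtimes\cP^\flat_\beta\cong\mathbb S^*\cP^\flat_{\alpha+\beta}$ and $\cM^\flat_\alpha\boxtimes\cM^\flat_\beta\cong\mathbb S^*\cM^\flat_{\alpha+\beta}$.
\end{lemma}
\begin{proof}
At such a point $s$, the map $\mathbb S$ is a local isomorphism, and no weight mixing the two groups of variables vanishes. So $\zeta$ is a unit, and $N^s$, $G^s$ and the moment map are block diagonal. A block diagonal point is stable, or nilpotent, exactly when both blocks are. Now apply \eqref{eq:stalk} and the K\"unneth formula.
\end{proof}

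\begin{lemma}\label{lem:coinv}
Restriction identifies $\cM^\flat_\alpha$ with $\cP^\flat_\alpha/\sum_{d\neq0}\cP^\flat_{\alpha-d}\star\cP^\flat_d$.
\end{lemma}
\begin{proof}
Let $V'\subset V$ be the subrepresentation generated by $W$. Stratify $N_\alpha$ by $d=\dim V/V'$. On the stratum $d$, a point of $Z^\flat_\alpha$ is an extension of a point $V''\in Z^\flat_d$ by a stable point $(V',W)\in Z^\flat_{\alpha-d}$.

The remaining block of the moment map is linear in the extension data. Its cokernel is dual to the space of morphisms $V'\to V''$ that kill the image of $W$, and this space is zero by stability. So the extensions form a vector bundle. By the Thom isomorphism, the stratum contributes $\mathbb S_*$ of a twist of $\cM^\flat_{\alpha-d}\boxtimes\cP^\flat_d$.

These sheaves are even, so the long exact sequences of the stratification break into short ones. In particular $\cP^\flat\to\cM^\flat$ is onto. The product $\cP^\flat_{\alpha-d}\star\cP^\flat_d$ is supported on the strata $\geq d$, and on the stratum $d$ it restricts to the Thom isomorphism above. The claim follows by descending induction on $d$.
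\end{proof}

Thus $\cM^\flat$ is a left module over the Hall algebra. Let $\Xi\subset E$ be the subgroup generated by $\hbar$ and the $t_h$. Since $\cM_d=0$ for $d\ne0$, Lemma~\ref{lem:locality} shows that $\cM^\flat_\alpha$ has finite support over $(t,u)$, with all coordinates in $u+\Xi$. Hence
\[
M^\flat_\alpha[\lambda]=\pi_*\cM^\flat_\alpha[\lambda]
\]
is a vector bundle on $B_w$.

The variety $Z_\alpha^{\st}$ is smooth with normal bundle $\hbar\mathfrak g_v$. So $M_\alpha[\lambda]$ is the elliptic cohomology of $\fM_\alpha$ with coefficients in $\Theta(T^{1/2})\otimes\LL_{\lambda+\hbar m(\alpha)}$, for the polarization $T^{1/2}=\Rep_\alpha-\hbar\mathfrak g_v$. The bundle $M^{\nil}_\alpha[\lambda]$ is the same with supports in $\fL_\alpha$.

Comparing multipliers gives $\Theta(T\fM_\alpha)=\Theta(T^{1/2})^2\otimes\LL_{\hbar(2m(\alpha)-\bar\alpha)}$. Poincar\'e duality on the fixed loci therefore gives a perfect pairing
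\begin{equation}\label{eq:pairing}
\pair{\ ,\ }:M_\alpha[\lambda]\otimes M^{\nil}_\alpha[-\lambda-\hbar\bar\alpha]\to\cO_{B_w}.
\end{equation}

\begin{lemma}\label{lem:cyclic}
The map $\cP_v^{\nil}\to\cM^{\nil}_{v,w}$, $p\mapsto p\star1_w$, is onto over every point $b=(t,u)$.
\end{lemma}
\begin{proof}
On stalks, and up to a unit, the map is pullback to $(Z_v^{\nil}\times\Hom(W,V))^s$ followed by restriction along \eqref{eq:open}. Restriction to an open set is onto on the lowest weight part of Borel--Moore homology. The target is a summand of $H_*(\fL^b_{v,w})$. This is pure, because the projective variety $\fL^b_{v,w}$ is homotopy equivalent to the smooth variety $\fM^b_{v,w}$.
\end{proof}

\section{Local modules on the colored Hilbert scheme}\label{sec:local}
From now on, sheaves are restricted to the fiber over $t$ unless we say otherwise. After restriction $\cP^\flat_d$ may have torsion, so its sections need not be functions. Coherent sheaves on $E^{(v)}$ will be regarded as algebraic when convenient.

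\subsection{A vanishing theorem}\label{subsec:vanishing}
In this subsection $\cP$ stands for the unframed algebra $\cP^\flat$. Put
\[
\cF_v\circledast\cP_d=\mathbb S_*(\cF_v\boxtimes\cP_d\otimes\mathcal L_{v,d}),
\]
where $\mathcal L_{v,d}$ is the flat bundle whose dual has the rational section $\zeta$. Its multipliers lie in $\hbar\Z^I$. A right module is a family of coherent sheaves $\cF_v$ on $E^{(v)}$ with an associative unital action $\cF_v\circledast\cP_d\to\cF_{v+d}$. On stalks the action is a sum of maps
\begin{equation}\label{eq:stalkaction}
(\cF\boxtimes\cP)_{(z,x)}\to\cF_{z\sqcup x}.
\end{equation}
We denote the image of \eqref{eq:stalkaction} by $\cF_z\star\cP_x$.

\begin{definition}\label{def:local}
A right module $\cF$ is \emph{local} if there is a finite set $D\subset E$ such that \eqref{eq:stalkaction} is an isomorphism whenever $x$ is unlinked from $z\cup D$.
\end{definition}

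By Lemma~\ref{lem:locality}, the modules $\cP(D)$ and $\cP_{\bullet,w}|_u$ are local. For any right module put
\[
F^k=\sum_{|d|\geq k}\cF\star\cP_d,\qquad\cC=\cF/F^1 .
\]

\begin{theorem}\label{thm:local}
Let $\cF$ be a local module.
\begin{enumerate}
\item Each $\cC_v$ has finite support.
\item The action induces isomorphisms $\varphi_k:\bigoplus_{|d|=k}\cC_{v-d}\circledast\cP_d\to F^k_v/F^{k+1}_v$.
\item For non-resonant $\nu$ we have $H^*(F^1_v\otimes\LL_\nu)=0$. Hence $H^{>0}(\cF_v\otimes\LL_\nu)=0$ and $H^0(\cF_v\otimes\LL_\nu)\cong H^0(\cC_v\otimes\LL_\nu)$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Write a point as $z=z^D\sqcup z^\circ$, where $z^D$ consists of the coordinates joined to $D$ by a chain of links inside $z$. Locality gives
\begin{equation}\label{eq:split}
(\cF\boxtimes\cP)_{(z^D,z^\circ)}\cong\cF_z .
\end{equation}
So $\cC_z=0$ unless $z^\circ$ is empty, and this happens for only finitely many $z\in E^{(v)}$.

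(2) The map $\varphi_k$ is onto by definition. We first show that it is injective at every point $z$ with $|z^\circ|=k$. By the proof of (1), the stalk of its source there is $(\cC\boxtimes\cP)_{(z^D,z^\circ)}$. In view of \eqref{eq:split}, we must show that $F^{k+1}_z\subset F^1_{z^D}\star\cP_{z^\circ}$.

Let $z=y\sqcup x$ with $|x|>k$. Split $y=y_1\sqcup y_2$ and $x=x_1\sqcup x_2$ according to $z=z^D\sqcup z^\circ$. Then $x_1$ is not empty. Locality of $\cF$ and of $\cP$ gives
\[
\cF_y\star\cP_x=\cF_{y_1}\star\cP_{y_2}\star\cP_x\subset\cF_{y_1}\star\cP_{x_1\sqcup z^\circ}=\cF_{y_1}\star\cP_{x_1}\star\cP_{z^\circ}\subset F^1_{z^D}\star\cP_{z^\circ}.
\]

Now suppose $\ker\varphi_k\neq0$. Its support then contains an associated subvariety of the source. Such a subvariety has the form $\mathbb S(\{y\}\times Y)$, where $y$ is in the support of $\cC$ and $Y$ is an associated subvariety of some $\cP_d$ with $|d|=k$. Since $\cP_d$ is equivariant for the connected group $E$, the variety $Y$ is translation invariant. It therefore contains a point $x$ unlinked from $y\cup D$. For $z=y\sqcup x$ we have $z^\circ=x$, so $\varphi_k$ is injective at $z$. This is a contradiction.

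(3) By (1) and (2), it suffices to show that $\mathcal G=\cP_d\otimes\LL_{\nu'}$ is acyclic for $d\neq0$ and $\nu'\in\nu+\hbar\Z^I$. Let $a:E\times E^{(d)}\to E^{(d)}$ be the translation action. Then $a^*\mathcal G\cong\LL_{\nu'\cdot d}\boxtimes\mathcal G$, which is acyclic by \eqref{eq:nonres}. On the other hand, $a$ is isomorphic to the second projection, so $H^*(a^*\mathcal G)=H^*(E,\cO)\otimes H^*(\mathcal G)$. Hence $H^*(\mathcal G)=0$.
\end{proof}

\begin{corollary}\label{cor:Psi}
Restriction $\pi_*\cP^\flat_\alpha[\lambda]\to M^\flat_\alpha[\lambda]$ is an isomorphism near $\{t\}\times\C^w$, compatibly with base change. Its inverse $\Psi$ is holomorphic in $(t,u,\lambda)$.
\end{corollary}
\begin{proof}
The kernel of $\cP^\flat_\alpha[\lambda]\to\cM^\flat_\alpha[\lambda]$ is flat over the base by Proposition~\ref{prop:flat}. Its fiber at $(t,u,\lambda)$ is acyclic by Lemma~\ref{lem:coinv} and Theorem~\ref{thm:local}. So all its direct images vanish near that point.
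\end{proof}

\subsection{Rational sections}
From here on $\hbar$ has infinite order. Fix a non-empty subset $\Sigma\subset E$ stable under $\Xi$, for instance $\Sigma=\Xi$ or $\Sigma=E$. For a sheaf $\cF$ on $E^{(d)}$, let
\[
\Gamma_\Sigma(\cF)=\varinjlim_DH^0(\cF(D)),
\]
where $D$ runs over the effective divisors supported in $\Sigma$. These are the algebraic sections of $\cF$ on the affine open sets $(E\setminus D)^{(d)}$. This is the functor of rational sections of \cite[\S7.1]{YZ}, with poles allowed on $\Sigma$.

Let $u\in\C^w$ have its coordinates over $\Sigma$, and let $D_u\subset\Sigma$ be the set of points linked to $u$. By Lemma~\ref{lem:locality}, the map $p\mapsto1_w\star p$ identifies $\cP^\flat_d$ with $\cP^\flat_{d,w}|_u$ on $(E\setminus D_u)^{(d)}$. Restricting $\Psi(a)$ to this open set defines a map
\[
\epsilon:M^\flat_{d,w}[\lambda]|_u\to\Gamma_\Sigma(\cP^\flat_d[\lambda+\hbar w]).
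\]
Let $\cK^\flat_d\subset\cP^\flat_{d,w}|_u$ be the subsheaf of sections killed by a power of $\vartheta_{D_u}$. The function $\vartheta_{D_u}$ is multiplicative under unions, and it is invertible at configurations unlinked from $u$. Hence $\cK^\flat$ is a local submodule.

\begin{prop}\label{prop:strings}
Every $p\in\Gamma_\Sigma(\cP^\flat_d[\lambda])$ equals $\epsilon(a)$ for some $w$, some $u\in\C^w$ over $\Sigma$, and some $a\in M^\flat_{d,w}[\lambda-\hbar w]|_u$.
\end{prop}
\begin{proof}
Let $p$ be a section of $\cP^\flat_d(D)[\lambda]$. Only finitely many points can be reached from $D$ by at most $|d|$ links. As $\hbar$ has infinite order, we can choose $N$ so that none of them lies in $D+N\hbar$.

At each vertex take the framing parameters $c+j\hbar$, for $c\in D$ (with multiplicity) and $0\leq j<N$. The product in \eqref{eq:vac} telescopes:
\begin{equation}\label{eq:telescope}
p'\star1_w=\pm\,p'\cdot\vartheta_{D+N\hbar}/\vartheta_D .
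\end{equation}

View $\mathcal I=(\cP^\flat_{d,w}|_u)/\cK^\flat_d$ as a sheaf of rational sections of $\cP^\flat_d$. We claim that it contains $\cP^\flat_d(D)$. Given $z\in E^{(d)}$, form the graph of links on its coordinates. Let $z'$ be the union of the components that meet $D$, and let $z''$ be the rest. Then $z'$ and $z''$ are unlinked, $\vartheta_{D+N\hbar}(z')\neq0$, and $\vartheta_D(z'')\neq0$. By \eqref{eq:telescope} and Lemma~\ref{lem:locality}, the image of $\cP^\flat_{z'}\star1_w\star\cP^\flat_{z''}$ in $\mathcal I_z$ is $\vartheta_D^{-1}\cP^\flat_z$. This proves the claim.

So $p$ is a global section of a non-resonant twist of $\mathcal I$. The same twist of $\cK^\flat_d$ has $H^1=0$ by Theorem~\ref{thm:local}. Hence $p$ lifts to a global section of $\cP^\flat_{d,w}[\lambda-\hbar w]|_u$. By Corollary~\ref{cor:Psi} this lift is $\Psi(a)$ for some $a$.
\end{proof}

\section{Gauss decomposition of the elliptic $R$-matrix}\label{sec:R}
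In this section $\alpha$ has framing $w$ with parameters $u$, and $\beta$ has framing $w'$ with parameters $u'$. We call $u$ and $u'$ \emph{separated} if $u+\Xi$ and $u'+\Xi$ are disjoint.

\subsection{Separated framings}
Near a separated point, Lemma~\ref{lem:locality} gives an isomorphism
\[
\kappa=\kappa_{w,w'}:\bigoplus M^\flat_\alpha[\lambda]\otimes M^\flat_\beta[\lambda+\hbar\bar\alpha]\to M^\flat_{\alpha+\beta}[\lambda],\qquad a\otimes b\mapsto ab\zeta .
\]
The sum is over all decompositions of the dimension vector.

Let $\Gm$ scale the summand $W$ of $W\oplus W'$. Its fixed components are $F_{\alpha,\beta}=\fM_\alpha\times\fM_\beta$. We use the chamber in which a point is attracted to $F_{\alpha,\beta}$ when $W$ generates a subrepresentation of dimension $\alpha$. Let $N^-$ be the repelling part of the normal bundle. A comparison of weights gives
\[
\vartheta(N^-)=\zeta\cdot\vartheta\big(T^{1/2}|_{F_{\alpha,\beta}}-T^{1/2}F_{\alpha,\beta}\big).
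\]
So $\kappa(a\otimes b)$ is the class that restricts to $\vartheta(N^-)\,a\otimes b$ on $F_{\alpha,\beta}$ and to zero on the other components. The localization formula now gives
\begin{equation}\label{eq:kappadual}
\pair{\kappa_{w,w'}(a\otimes b),\kappa_{w',w}(b^*\otimes a^*)}=\pair{a,a^*}\pair{b,b^*}.
\end{equation}
Here and below, starred vectors lie in $M^{\nil}$, and vectors of different degrees pair to zero.

The map $R^0=\kappa_{w',w}^{-1}\kappa_{w,w'}$ is multiplication by
\begin{equation}\label{eq:Phi}
\Phi=\frac{\zeta(z,u\,|\,z',u')}{\zeta(z',u'\,|\,z,u)}=\prod_{i,k}\hh_i(u^i_k)\prod_{i,a}\Phi_i(z^i_a),
\end{equation}
followed by the exchange of factors. In this formula
\[
\hh_i(c)=\prod_b\rho(z'^i_b-c)^{-1},\qquad\Phi_i(c)=\frac{\zeta(c\,|\,z',u')}{\zeta(z',u'\,|\,c)}\quad(c\text{ of color }i)
\]
are tautological classes on $\fM_\beta$. The $\Phi_i$ are the Cartan currents. We abbreviate $\hh(u)=\prod_{i,k}\hh_i(u^i_k)$.

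\subsection{The coaction}
Let $a$ be a germ of a section of $M^\flat_\alpha[\lambda]$ at a point $u$ over $\Sigma$. Let $D\subset\Sigma$ be a finite set containing all points linked to $u$ or to the support of some $\cM^\flat_{\alpha-d}|_u$.

For $z$ in this support and $x\in(E\setminus D)^{(d)}$, Lemma~\ref{lem:locality} makes $\Psi(a)(z\sqcup x)/\zeta(z,u\,|\,x)$ a section of $\cP^\flat_{\alpha-d}\boxtimes\cP^\flat_d$. It is meromorphic in $x$. Project the first factor to $\cM^\flat$ and sum over $d$. On every infinitesimal neighborhood of $u$ we obtain a finite sum
\begin{equation}\label{eq:delta}
\delta(a)=\sum a_{(0)}\otimes a_{(1)}\in\bigoplus_dM^\flat_{\alpha-d}[\lambda]\otimes_\C\Gamma_\Sigma\big(\cP^\flat_d[\lambda+\hbar(\bar\alpha-\bar d)]\big).
\end{equation}
Its two extreme terms are $a\otimes1$ and $1_w\otimes\epsilon(a)$.

Using \eqref{eq:dyn}, define
\[
S=S_{w,w'}:M_\alpha[\lambda]\otimes M_\beta[\lambda+\hbar\bar\alpha]\to M_{\alpha+\beta}[\lambda],\qquad a\otimes b\mapsto\Psi(a)\star b .
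\]
This map is holomorphic for all $u,u'$ and all parameters near $(t,\lambda)$.

\begin{lemma}\label{lem:S}
Near a separated point, $S(a\otimes b)=\sum\kappa(a_{(0)}\otimes a_{(1)}\star b)$. In particular $R^+=\kappa^{-1}S$ is unitriangular and $S$ is invertible there. The same formula shows that $S$ preserves $M^{\nil}$ there.
\end{lemma}
\begin{proof}
A point in the support of $\cM_{\alpha+\beta}$ has the form $z\sqcup z'$, with $z\subset u+\Xi$ and $z'\subset u'+\Xi$. The germ of $\Psi(a)\star b$ at this point is a sum over the decompositions $z'=x\sqcup y$, with $b$ taken at $y$ and $\Psi(a)$ at $z\sqcup x$. By definition, the latter germ is $\sum\tilde a_{(0)}\star a_{(1)}$, where $\tilde a_{(0)}$ lifts $a_{(0)}$ near $z$. By associativity we get $\sum\tilde a_{(0)}\star(a_{(1)}\star b)$. At the unlinked pair $(z,z')$ this is the right side.
\end{proof}

\subsection{Stable envelopes}
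The elliptic stable envelope for our chamber and polarization has the same source and target as $S$. It is meromorphic in all parameters and has the following properties \cite{AO,O1}.
\begin{enumerate}
\item[(i)] Its image is supported on the union of the attracting sets of the components $F_{\alpha-d,\beta+d}$, $d\in\N^I$.
\item[(ii)] Its restriction to $F_{\alpha,\beta}$ is multiplication by $\vartheta(N^-)$.
\item[(iii)] For general values of the other parameters, it is holomorphic and $\Lambda$-periodic along the line $u+(s,\dots,s)$, $s\in\C$.
\end{enumerate}
The normalization (ii) differs from that of \cite{AO} by a sign.

\begin{prop}\label{prop:stab}
The map $S$ is the elliptic stable envelope. It satisfies
\begin{gather}
S(S(a\otimes b)\otimes c)=S(a\otimes S(b\otimes c)),\label{eq:triangle}\\
\pair{S_{w,w'}(a\otimes b),S_{w',w}(b^*\otimes a^*)}=\pair{a,a^*}\pair{b,b^*}.\label{eq:Sdual}
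\end{gather}
\end{prop}
\begin{proof}
We let $t$ vary. The class $\Psi(a)\star b$ is supported on the points that have a subrepresentation of dimension $\alpha$ with framing $W$. This is (i). Property (ii) is the term $d=0$ in Lemma~\ref{lem:S}. Property (iii) holds by Corollary~\ref{cor:Psi}, since $\cP_\alpha$ is periodic in $u$ and $\zeta$ does not involve $u$.

These properties determine the map \cite[\S3.5]{AO}, \cite[Theorem~1]{O1}. We recall why. Suppose two such maps differ, and take $d$ minimal such that their difference restricts non-trivially to $F_{\alpha-d,\beta+d}$. Then $d\neq0$ by (ii), and the restriction is divisible by $\vartheta(N^-)$ by (i). Trivialize $M_\alpha$ and $M_{\alpha-d}$ along the line in (iii) by translating $z$ and $u$ together. The entries of the quotient become holomorphic sections on $E$ of a bundle $\LL_{\pm\lambda\cdot d+k\hbar}$ with $k\in\Z$. They vanish by \eqref{eq:nonres}, a contradiction.

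The two identities are \cite[Propositions~3.3 and 3.4]{AO}; we check them in our normalization. The product $\Psi(a)\star\Psi(b)$ is a global section, so it equals $\Psi(S(a\otimes b))$. This gives \eqref{eq:triangle}. In \eqref{eq:Sdual}, the supports of the two classes meet inside the core, so the left side is holomorphic in $u$. It is unitriangular by Lemma~\ref{lem:S} and \eqref{eq:kappadual}. Its off-diagonal entries vanish by the argument just given.
\end{proof}

\subsection{The $R$-matrix}
The Aganagic--Okounkov $R$-matrix is $R=S_{w',w}^{-1}S_{w,w'}$. By Lemma~\ref{lem:S}, it is regular at our fixed $(t,\lambda)$ whenever $u$ and $u'$ are separated.

We take matrix coefficients in the factor with framing $w$. Let $a\in M_\alpha[\lambda]$ and $a^*\in M^{\nil}_{\alpha'}[\lambda^*]$, where $\lambda^*=-\lambda-\hbar(\bar\alpha+\mu)$ and $\mu\in\Z^I$. For every $\beta$ with $\bar\beta=\mu$ we get an operator
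\[
L(a^*,a):M_\beta[\lambda+\hbar\bar\alpha]\to M_{\beta+\alpha-\alpha'}[\lambda],\qquad b\mapsto\pair{R(a\otimes b),a^*}.
\]
A section $p$ of $\cP_d$ acts on $M$ by the raising operator $b\mapsto p\star b$. A section $p^*$ of $\cP^{\nil}_d$ acts on $M^{\nil}$ in the same way. Its transpose under \eqref{eq:pairing} is a lowering operator $p^{*\dagger}$ on $M$.

\begin{theorem}\label{thm:gauss}
We have $R=R^-R^0R^+$, where $R^-$ is the transpose of the operator $R^+$ on $M^{\nil}\otimes M^{\nil}$. Consequently
\begin{equation}\label{eq:L}
L(a^*,a)=\sum a^{*\dagger}_{(1)}\circ\pair{\Phi\,a_{(0)},a^*_{(0)}}\circ a_{(1)} .
\end{equation}
In particular,
\begin{equation}\label{eq:Lvac}
L(1_w,1_w)=\hh(u),\qquad L(1_w,a)=\hh(u)\circ\epsilon(a),\qquad L(a^*,1_w)=\epsilon(a^*)^\dagger\circ\hh(u).
\end{equation}
\end{theorem}
\begin{proof}
Write $R=(S_{w',w}^{-1}\kappa_{w',w})\,R^0R^+$. By \eqref{eq:kappadual} and \eqref{eq:Sdual}, the first factor is the transpose of $\kappa_{w,w'}^{-1}S_{w,w'}$ on the dual spaces. Now insert Lemma~\ref{lem:S} for $M$ and for $M^{\nil}$.
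\end{proof}

\begin{example}
Let $Q$ have one vertex and no arrows, and let $\alpha=(1,1)$. Then $\cP_\alpha=\cO_E(u)$ and $\cM_\alpha=\cO_E(u)/\cO_E$. If $a$ has residue $1$, then
\[
\epsilon(a)=\frac{\vartheta(z-u-\lambda)}{\vartheta(z-u)\vartheta(-\lambda)},
\]
which is the Drinfeld current. For $w'=1$ and $s=u'-u$, the vector $L(1_w,a)1_{w'}$ has residue $\frac{\vartheta(s-\lambda)\vartheta(\hbar)}{\vartheta(s-\hbar)\vartheta(\lambda)}$. Up to conventions, this is the off-diagonal entry of Felder's $R$-matrix.
\end{example}

\section{The elliptic quantum group as a Hall double}\label{sec:main}
\subsection{The two algebras}\label{subsec:defU}
Fix a non-resonant coset $\fO=\lambda_0+\hbar\Z^I$. For $\lambda\in\fO$ and $\mu\in\Z^I$, let $\MM_{\lambda,\mu}$ be the direct sum, over all $\beta=(v',w')$ with $\bar\beta=\mu$, of the spaces of meromorphic sections of $M_\beta[\lambda]$ on $\C^{w'}$. Put $\MM=\bigoplus\MM_{\lambda,\mu}$, with projectors $1_{\lambda,\mu}$. The \emph{components} of an operator $X$ are the operators $X1_{\lambda,\mu}$. The projectors play the role of the functions of $\lambda$ and $\lambda+\hbar\mu$ in Felder's definition.

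By the \emph{coefficients} of an operator that depends on $u$ or $c$, we mean its Taylor coefficients at all points over $\Sigma$.

\begin{definition}
The \emph{elliptic quantum group} $\bU\subset\End\MM$ is generated by the components of the coefficients of the following operators:
\begin{enumerate}
\item $L(a^*,a)$, for all $w$ and all holomorphic germs $a$, $a^*$;
\item the inverses $\hh_i(c)^{-1}$ of the vacuum matrix coefficients.
\end{enumerate}
We let $\bU^+$ be the span of the coefficients obtained in the same way from $R^+$, for fixed $\lambda$ and all $\mu$ at once. We define $\bU^-$ likewise from $R^-$, for fixed $\lambda^*$.
\end{definition}

The Gauss decomposition is unique, so $\bU^\pm$ depend only on the $R$-matrices. On the Hall side, put
\[
\bP=\bigoplus_{d,\ \lambda\in\fO}\Gamma_\Sigma(\cP_d[\lambda]),\qquad\bP^{\nil}=\bigoplus_{d,\ \lambda\in-\fO}\Gamma_\Sigma(\cP^{\nil}_d[\lambda]).
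\]
These are algebras under $\star$, a product being zero unless the parameters match as in \eqref{eq:dyn}. They act on $\MM$ by the operators $p$ and $p^{*\dagger}$, which are holomorphic at every $u'$ separated from their poles.

Let $\bU^0$ be the algebra generated by the coefficients of $\hh_i(c)^{\pm1}$ and $\Phi_i(c)$. The \emph{Hall double} is the algebra generated by the components of these three kinds of operators.

\subsection{The comparison}
\begin{theorem}\label{thm:main}
The space $\bU^+$ is the image of $\bP$, and $\bU^-$ is the image of $\bP^{\nil}$. The algebra $\bU$ is the Hall double, and
\[
\bU=\bigoplus_{\lambda,\mu}\bU^-\bU^0\bU^+1_{\lambda,\mu}.
\]
\end{theorem}
\begin{proof}
By \eqref{eq:delta} and Lemma~\ref{lem:S}, the coefficients of $R^+$ are given by elements of $\bP$. The matrix coefficient from $a$ to $1_w$ is $\epsilon(a)$, so every element occurs by Proposition~\ref{prop:strings}. The same argument applies to $R^-$. In the rest of the proof we omit the projectors.

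Let $\mathbf L$ be the span of the coefficients of all $L(a^*,a)$. On an infinitesimal neighborhood of $u$, the sheaf $\cM_{\alpha-d}$ has finite length and is supported over $\Sigma$. So the coefficients of $\pair{\Phi\,a_{(0)},a^*_{(0)}}$ are linear combinations of Taylor coefficients of \eqref{eq:Phi} in $(z,u)$, and they lie in $\bU^0$. By \eqref{eq:L},
\begin{equation}\label{eq:Lin}
\mathbf L\subset\bU^-\bU^0\bU^+.
\end{equation}
Hence $\bU$ is contained in the Hall double.

Conversely, $\bU^\pm\subset\bU$ by \eqref{eq:Lvac} and Proposition~\ref{prop:strings}. To obtain $\Phi_i$, take $\alpha=\alpha'=(e_i,e_i)$. Then $\fM_\alpha$ is an affine space on which $z=u$. If $\pair{a,a^*}=1$, formula \eqref{eq:L} reads
\[
L(a^*,a)=\hh_i(u)\Phi_i(u)+\epsilon(a^*)^\dagger\,\hh_i(u)\,\epsilon(a).
\]
Thus the coefficients of $\Phi_i$ lie in $\bU$, and $\bU$ is the Hall double.

It remains to see that $\bU^-\bU^0\bU^+$ is closed under products. Let $\phi$ be $\hh_i(c)^{\pm1}$ or $\Phi_i(c)$. It is multiplicative under unions of configurations, so
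\[
\phi\circ p=(\phi p)\circ\phi,\qquad p\circ\phi=\phi\circ(\phi^{-1}p).
\]
The coefficients of $\phi^{\pm1}p$ again have poles only on $\Sigma$. Hence $\bU^0\bU^+=\bU^+\bU^0$. By transposition, $\bU^0\bU^-=\bU^-\bU^0$.

Next we show that $\mathbf L\mathbf L\subset\mathbf L$. By \eqref{eq:triangle},
\[
L(a_1^*,a_1)L(a_2^*,a_2)=L\big(a^*,S(a_1\otimes a_2)\big),\qquad a^*=(a_1^*\otimes a_2^*)\circ S^{-1}.
\]
The covector $a^*$ is meromorphic in $u=(u_1,u_2)$ by Lemma~\ref{lem:S}. Choose a non-zero holomorphic germ $f(u)$ such that $fa^*$ is holomorphic. Then $f$ times the left side has its coefficients in $\mathbf L$. Multiplication by $f$ is injective on power series with coefficients in $(\End\MM)/\mathbf L$. So the left side itself has its coefficients in $\mathbf L$.

Finally, \eqref{eq:Lvac} and \eqref{eq:Lin} give
\[
\bU^+\bU^-\subset\bU^0\mathbf L\mathbf L\bU^0\subset\bU^0\bU^-\bU^0\bU^+\bU^0=\bU^-\bU^0\bU^+.\qedhere
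\]
\end{proof}

\section{The PBW theorem}\label{sec:pbw}
In this section we show that the two Hall algebras act faithfully, that normal forms are unique, and we compute dimensions.

\subsection{Faithfulness}
Call $p\in\Gamma_E(\cP^\flat_d[\lambda])$ \emph{null} if $p\star1_{w'}=0$ in $M^\flat_{d,w'}$ for all $w'$. It is enough to test this at very general $u'$.

\begin{theorem}\label{thm:faithful}
A null section is zero. Hence $\bP\cong\bU^+$ and $(\bP^{\nil})^{\mathrm{op}}\cong\bU^-$.
\end{theorem}

For the full CoHA we need a lemma.

\begin{lemma}\label{lem:singular}
Let $d\neq0$ and $a\in M_{d,w}[\lambda]|_u$. If $\delta(a)=a\otimes1+1_w\otimes p$ with $p$ null, then $a=0$.
\end{lemma}
\begin{proof}
Let $u'$ be separated from $u$, and let $b^*\in M^{\nil}_{d,w'}|_{u'}$. By \eqref{eq:Sdual},
\[
\pair{S(a\otimes1_{w'}),S(b^*\otimes1_w)}=0 .
\]
By the hypothesis and Lemma~\ref{lem:S}, we have $S(a\otimes1_{w'})=\kappa(a\otimes1_{w'})$. So \eqref{eq:kappadual} turns this equation into $\pair{a,\epsilon(b^*)\star1_w}=0$.

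Fix $c\notin u+\Xi$, and apply Proposition~\ref{prop:strings} with $\Sigma=c+\Xi$. It shows that $\epsilon(b^*)$ can be any section of the relevant twist of $\cP^{\nil}_d$ on $(E\setminus c)^{(d)}$. This open set is affine and contains the support of $\cM^{\nil}_{d,w}|_u$. By Lemma~\ref{lem:cyclic}, the vectors $\epsilon(b^*)\star1_w$ exhaust $M^{\nil}_{d,w}|_u$. Hence $a=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:faithful}]
First let $\flat=\nil$ and $p\neq0$. Choose a point $z$, away from the poles, at which the germ of $p$ is non-zero. Let $u'$ consist of $N$ copies of $z$. As in Lemma~\ref{lem:cyclic}, the stalk at $z$ of the map $p\mapsto p\star1_{w'}$ is restriction along the fixed locus of \eqref{eq:open}. The codimension of the complement tends to infinity with $N$, so the kernel lies in arbitrarily high degree. By Krull's intersection theorem, the germ of $p$ survives for large $N$. The corresponding summand of $p\star1_{w'}$ is holomorphic near $u'$ and non-zero. So $p$ is not null.

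We treat the full CoHA in three steps.

\emph{Step 1: the submodule $\cK\subset\cP_{\bullet,w}|_u$ is zero.} Otherwise take $v$ minimal with $\cK_v\neq0$. Then $v\neq0$, and $\cK_v$ has finite support by Theorem~\ref{thm:local}(1). So $\cK_v[\lambda]$ has a non-zero global section $\Psi(a)$. Locality of $\cK$ and minimality of $v$ give $\delta(a)=a\otimes1$. This contradicts Lemma~\ref{lem:singular}.

Now let $p$ be null of degree $d\neq0$. We assume the theorem in smaller degrees, for all non-resonant parameters.

\emph{Step 2: away from its poles, $p$ vanishes near every point $z_1\sqcup z_2$ with $z_1,z_2$ unlinked and non-empty.} By Lemma~\ref{lem:locality}, $\Delta p=p/\zeta$ is a section of $\cP_{d_1}\boxtimes\cP_{d_2}$ on the set of unlinked pairs avoiding the poles. For $j=1,2$, let $\phi_j:\cP_{d_j}\to\cM_{d_j,w_j}|_{u_j}$ be the action on the vacuum, with $u_1,u_2$ very general. Up to a unit, $(\phi_1\boxtimes\phi_2)(\Delta p)$ is a summand of $p\star1_{w_1+w_2}$. So it is zero.

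It follows that $(1\boxtimes\phi_2)(\Delta p)$, which is a finite collection of rational sections of $\cP_{d_1}$, is null. It vanishes by induction. Next restrict $\Delta p$ to $Y\times E^{(d_2)}$, where $Y\subset E^{(d_1)}$ is a finite subscheme avoiding the poles. We get a finite collection of rational sections of $\cP_{d_2}$, which are null by what we just proved. They vanish by induction. As $Y$ is arbitrary, $\Delta p=0$.

\emph{Step 3.} Write $p=\epsilon(a)$ by Proposition~\ref{prop:strings}. By Step 2, the germ of $\Psi(a)$ at any unlinked pair of non-empty configurations lies in $\cK$. It is zero by Step 1. Hence $\delta(a)=a\otimes1+1_w\otimes p$. Lemma~\ref{lem:singular} gives $a=0$, and so $p=0$.
\end{proof}

\subsection{Uniqueness of normal forms}
The fibers of $M_\beta$ are finite dimensional, so normal forms cannot be unique on a single quiver variety. They are unique in the following stable sense. In the statement, each sheaf is twisted by the flat bundle that makes the composition defined.

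\begin{theorem}\label{thm:normal}
Fix $n\in\N$, $\gamma\in\Z^I$, and a non-zero effective divisor $D$. There are $v_0,w_0\in\N^I$ with the following property. For $v\geq v_0$, $w'\geq v+w_0$, $\lambda\in\fO$ and very general $u'$, the map $p^*\otimes h\otimes p\mapsto p^{*\dagger}hp$ from
\[
\bigoplus_{|d|,|d^*|\leq n}H^0(\cP^{\nil}_{d^*}(D))\otimes H^0(\cO_{E^{(v+d)}}(D))\otimes H^0(\cP_d(D))
\]
to $\bigoplus_{v'}\Hom(M_{v,w'}[\lambda+\hbar\gamma],M_{v',w'}[\lambda])|_{u'}$ is injective.
\end{theorem}
\begin{proof}
We begin with two observations.

(a) For large $w_1$ and very general $u_1$, the map $p\mapsto p\star1_{w_1}$ is injective on $H^0(\cP^\flat_d(2D)\otimes\LL_\nu)$. Indeed, this space is finite dimensional. By Theorem~\ref{thm:faithful}, finitely many mutually separated framings have no common kernel. By Lemma~\ref{lem:locality} we may take their union.

(b) For $K=\sum p^*\otimes h\otimes p$ in the summand $(d,d^*)$, put
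\[
\tilde K(x,y,z)=\sum p^*(y)\,h(x\sqcup y\sqcup z)\,p(x),\qquad z\in E^{(v-d^*)} .
\]
We claim that $K\mapsto\tilde K$ is injective for large $v$. The function $h$ has multiplier $\hbar(\bar d-\gamma)$. It lies in $\bigotimes_iS^{v_i+d_i}U_i$, where $U_i$ is the corresponding space of sections on $E$. Let $P$ and $P'$ be the spaces of twisted sections of $\cP_d\boxtimes\cP^{\nil}_{d^*}$ with poles bounded by $D$ and by $2D$.

For non-zero $\xi_i\in U_i$, multiplication by $\prod\xi_i(x^i_a)\prod\xi_i(y^i_b)$ is an injective map $P\to P'$, because the associated subvarieties of the sheaves are translation invariant. The transposes form a surjection $P'^*\otimes\cO(-d-d^*)\to P^*\otimes\cO$ on $\prod_i\mathbb P(U_i)$. After twisting by $\cO(v+d)$ with $v$ large, it is onto on global sections. This map on sections is the transpose of $K\mapsto\tilde K$, as one checks on $h=\bigotimes\xi_i^{v_i+d_i}$. The claim follows.

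Both properties persist when $w_1$ or $v$ increases. Each says that a flat twist of a fixed coherent kernel sheaf has no sections, which is a Zariski open condition on the twist. Since $E^I$ is noetherian, the bounds can be chosen uniformly for all non-resonant twists.

Now suppose that a non-zero element acts by zero. We may assume that $d-d^*$ is the same for all its terms. Take a non-zero term $K$ with $d$ maximal. Write $w'=w_1+w_2+w_3$, with $w_1,w_3$ as in (a) and $(w_2)_i>v_i+\deg D$. Use $\kappa$ to identify $M_{w'}$ with $M_{w_1}\otimes M_{w_2}\otimes M_{w_3}$.

Consider the block of the operator from degrees $(0,v-d^*,d^*)$ to degrees $(d,v-d^*,0)$. By maximality, only $K$ contributes to it, and only through the degrees $(d,v-d^*,d^*)$. Up to a unit, the block is the image of $\tilde K$ under the two vacuum actions, acting on the middle factor by multiplication. By (a), $\tilde K(\cdot,\cdot,z)=0$ for every $z$ in the support of $\cM_{v-d^*,w_2}$.

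This support contains every $z$ formed from distinct coordinates of $u_2$. A section of a line bundle of degree $\deg D$ with more than $\deg D$ zeros vanishes. Applying this to one variable at a time gives $\tilde K=0$, which contradicts (b).
\end{proof}

\subsection{Kac polynomials}\label{subsec:kac}
\begin{theorem}\label{thm:kac}
Let $D=(D_i)$ be effective divisors of degrees $n=(n_i)$. Then
\[
\sum_d\dim H^0\big(\cP^\flat_d(D)[\lambda]\big)\,y^d=\prod_{d\neq0}(1-y^d)^{-(n\cdot d)A_d(1)} .
\]
\end{theorem}
\begin{proof}
The module $\cP^\flat(D)$ is local. By Theorem~\ref{thm:local}, the dimension is therefore the Euler characteristic $\chi(\cP^\flat_d(D))$. It does not depend on the flat twist, and it depends on $D$ only through $n$.

It is also constant on the set of $t$ over which $\cP_d^\flat$ is flat. This set is the complement of a proper analytic subset of $\Lie T$, so it is connected. By Proposition~\ref{prop:flat} it contains both our $t$ and $0$, and $\cP^{\nil}_d=\cP_d$ for general $t$. We may thus take the full CoHA, $t=0$, and $D_i=n_i[0]$.

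In this case the Euler characteristic is $\dim\cC_d$, and $\cC_d$ is supported at $z=0$. The stalk of $\cP_d(D)$ there is $\prod(z^i_a)^{-n_i}\,\mathbf H_d\otimes\cO_0$. The ratio of $\rho(y)$ to $(\hbar-y)/y$ is a unit that equals $1$ at $\hbar=0$. So the product on these stalks is that of the ordinary CoHA, and it respects the grading $\mathbf H^k_d$.

Let $\mathsf C(q,y)$ be the graded character of $\cC$. Theorem~\ref{thm:local}(2) gives $\mathsf A(q,q^{-n}y)=\mathsf C(q,y)\mathsf A(q,y)$, as in the familiar formula for framed quiver moduli (compare \cite{Fr}). By Theorem~\ref{thm:davison},
\[
\mathsf C(q,y)=\Exp\Big(\sum_{d\neq0}A_d(q^{-1})\,(q^{-1}+\dots+q^{-n\cdot d})\,y^d\Big).
\]
Now put $q=1$.
\end{proof}

\section{Drinfeld currents and representations}\label{sec:rep}
\subsection{The Drinfeld currents}
Assume that $Q$ has no loops, so that $\cP_{e_i}=\cP^{\nil}_{e_i}=\cO_E$. Let $\mathfrak X^+_i(c,\nu)$ and $\mathfrak X^-_i(c,\nu)$ be the raising and lowering operators attached to the section
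\[
\frac{\vartheta(z-c-\nu)}{\vartheta(z-c)\vartheta(-\nu)}
\]
of $\cP_{e_i}\otimes\LL_\nu$. They act through Nakajima's Hecke correspondences. Up to the signs of the arguments and the twist by $\Theta(\Rep)$, they are the currents of \cite[\S7.1]{YZ}.

Give the arrows $h$ and $h^*$ of the double quiver the weights $t_h$ and $\hbar-t_h$. Consider the condition
\begin{equation}\label{eq:cond}
\text{$Q$ is Dynkin, or no closed path of positive length has weight $0$ in $E$.}
\end{equation}

\begin{corollary}\label{cor:currents}
Suppose that $Q$ has no loops and satisfies \eqref{eq:cond}. Then $\cP_d=\cP_d^{\nil}$ for all $d$, and the CoHA is generated by the $\cP_{e_i}$. The algebra $\bU$ is generated by the components of the coefficients of $\mathfrak X_i^\pm$, $\Phi_i$ and $\hh_i^{\pm1}$.
\end{corollary}
\begin{proof}
Under \eqref{eq:cond}, every point of $Z_d^s$ is nilpotent. Indeed, for a Dynkin quiver all preprojective modules are nilpotent. In general, the trace along a path of non-zero weight vanishes on $N_d^s$. Hence $\cP_d=\cP^{\nil}_d$.

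For a quiver without loops, the ordinary equivariant nilpotent CoHA is generated, without localization, by its components supported at one vertex \cite[\S5]{SV1}. The quivers $Q'$ in the proof of Proposition~\ref{prop:flat} have no loops, and the identification of stalks made there matches the shuffle kernels up to units. So $\cP^{\nil}$ is generated by the sheaves $\cP_{ne_i}=\cO_{E^{(n)}}$.

Given $z\in E^{(n)}$, order its coordinates so that $z_b-z_a\neq\hbar$ for $a<b$. This is possible because $\hbar$ has infinite order. The $n$-fold product at this ordered point is then $f\mapsto\sum_\sigma\sigma(gf/\Delta)$. Here $g$ is a unit, $\sigma$ runs over the stabilizer of the point, and $\Delta$ is the Vandermonde determinant of the stabilizer. This map is onto the invariant germs. So $\cP$ is generated by the $\cP_{e_i}$.

The sets $(E\setminus D)^{(d)}$ are affine, so $\bP$ and $\bP^{\nil}$ are generated by the spaces $\Gamma_\Sigma(\cP_{e_i}\otimes\LL_\nu)$. These are spanned by the coefficients of the section displayed above. Now apply Theorem~\ref{thm:main}.
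\end{proof}

\subsection{Irreducible modules}
Let $Q$ be arbitrary again. Let $b=(t,u')$, where no coordinate of $u'\in\C^{w'}$ lies over $\Sigma$. The coordinates may be in any special position relative to each other. Then $\bU$ acts on
\[
\mathbb V_b=\bigoplus_{v,\ \lambda\in\fO}M_{v,w'}[\lambda]|_b .
\]
By \eqref{eq:stalk}, each summand is isomorphic to $H^*(\fM^b_{v,w'})$. Submodules are understood to be graded by $v$.

\begin{corollary}\label{cor:modules}
\begin{enumerate}
\item The submodules of $\mathbb V_b$ correspond to the families of subsheaves of the $\cM_{v,w'}|_b$ that are stable under the raising and lowering operators given by local sections of $\cP$ and $\cP^{\nil}$. In particular, the lattice of submodules does not depend on $\fO$ or $\Sigma$.
\item The vacuum generates the unique irreducible submodule of $\mathbb V_b$.
\item Under \eqref{eq:cond}, the piece of this submodule in degree $v$, for each $\lambda$, is the image of $H^*_c(\fM^b_{v,w'})\to H^*(\fM^b_{v,w'})$.
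\end{enumerate}
\end{corollary}
\begin{proof}
(1) Put $\phi=\rho'/\rho$. This is an elliptic function with simple poles at $0$ and $\hbar$. The algebra $\bU^0$ contains the coefficients of $\hh_i(c)^{-1}\partial_c\hh_i(c)=\sum_a\phi(z^i_a-c)$.

We claim that the coefficients of $\phi(x-c)$ span the functions on any finite subscheme of $E\setminus\Sigma$. Otherwise a non-zero distribution $\xi$ in $x$ kills $\phi(x-c)$ identically in $c$. Choose $y$ in the support of $\xi$ such that $y+\hbar$ is not in the support. Then $\xi(\phi(x-c))$ has a pole at $c=y$, a contradiction.

Power sums generate symmetric functions, so a submodule consists of subsheaves. These do not depend on $\lambda$, because the operators $\hh_i(c)^{\pm1}$ are units that shift $\lambda$ by $\mp\hbar e_i$. Finally, sections in $\Gamma_\Sigma$ generate $\cP^\flat$ away from $\Sigma$. So the statement follows from Theorem~\ref{thm:main}.

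(2) By Lemma~\ref{lem:cyclic} and \eqref{eq:pairing}, every non-zero homogeneous vector is sent to the vacuum by a lowering operator.

(3) Here $\cP_d=\cP_d^{\nil}$, as in Corollary~\ref{cor:currents}. So the raising operators act on both $M$ and $M^{\nil}$, and by transposition so do the lowering operators. The image of $M^{\nil}|_b\to M|_b$ is thus a submodule. It is generated by the vacuum by Lemma~\ref{lem:cyclic}. By \eqref{eq:stalk}, this map is $H^*_c(\fM^b)\to H^*(\fM^b)$.
\end{proof}

For Dynkin $Q$, the components of $\fM^b$ are products of graded quiver varieties. The dimensions in (3) are then those of the weight spaces of simple modules over the quantum loop algebra, by \cite[\S14]{Nak}.

\end{document}
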